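# Sharp computational limits for denoising deformed rectangular matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a rank one $M\times N$ matrix with structured singular vectors in Gaussian noise, with $M$ comparable to $N$. It is conjectured that no efficient estimator has a smaller limiting risk than approximate message passing. We derive this lower bound, with its exact constant, from a hypothesis that contains no sharp constant: non-Gaussian component analysis with labels cannot be solved in quasi-polynomial time from a number of samples linear in the dimension. We also give a polynomial time reduction from the planted vector problem to every signal strength below the spectral threshold. It identifies the optimal polynomial time loss for sparse singular vectors, provided that the planted sparse vector problem is hard. The reductions themselves are unconditional.

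## 1. Introduction

A low rank matrix observed in noise is a basic model in statistics and signal processing, and its singular vectors are often known to be sparse or otherwise structured. Consider the observation

$$\tilde S=S+X,\qquad S=\frac{d}{\sqrt{MN}}\,uv^*,\tag{1.1}$$

where $d>0$ is fixed, and $u\in\mathbb R^M$, $v\in\mathbb R^N$ have norms close to $\sqrt M$, $\sqrt N$.

**Assumption 1.1.** The entries of $X$ are independent $\mathcal N(0,1/N)$ variables, independent of $S$, and $N/M\to c\in(0,\infty)$.

The leading singular vectors of $\tilde S$ are correlated with $u,v$ exactly when $d>c^{-1/4}$ [BN]. Ding [Di] obtained the rates of convergence and used them to construct a rotation invariant estimator and an estimator for sparse singular vectors. Both discard the components below $c^{-1/4}$.

Prior information allows one to do better. For product priors the Bayes risk is known [Mi], and it can be smaller than $d^2$ even when $d<c^{-1/4}$. For many priors, however, no efficient algorithm is known to attain it. We ask what efficient estimators can achieve in two regimes.

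**Regime (1).** $d<c^{-1/4}$, and the singular vectors have an arbitrary law.

**Regime (2).** $d$ is arbitrary, and $u$, $v$ have independent entries with given laws.

The expected answer in Regime (2) is the risk of approximate message passing (AMP) [LKZ]. In Regime (1), nothing should be possible for random sparse sign vectors with $N^a$ nonzero entries, $a>1/2$.

The evidence for these statements has been of two kinds. The first is sharp, but concerns restricted classes of algorithms. AMP is optimal among first order methods [CMW], and the risk of AMP or the spectral threshold is optimal among low degree polynomials [KWB, MoW, SW]. Sharp thresholds have also been deduced from forms of the low degree conjecture [DHSS].

The second kind covers all algorithms, by reduction from a problem believed to be hard [BR, MW, BBH, BB, BH]. These reductions determine rates, but not constants. To our knowledge, neither the threshold $c^{-1/4}$ nor the risk of AMP has been obtained by reduction from a problem with a polynomial margin of hardness.

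We give such reductions. The input is an $(M+N)\times p$ matrix $A$ that is Gaussian except in one unknown direction $w$, along which $Aw$ is close to $z=(u,v)$. Here $p$ is a small multiple of $N$. When $z$ has independent standardized entries, finding $w$ efficiently is believed to require about $p^{3/2}$ rows or more, far more than $A$ has.

To turn $A$ into $\tilde S$, we work backwards. We first simulate an observation with Gaussian singular vectors. Below the threshold, their posterior law is close to a centered Gaussian law with bounded covariance. We draw $p$ vectors from a slightly shrunken version of this law, correct their Gram matrices, and rotate them onto the columns of $A$. Every fixed unit combination of these vectors is again a posterior sample. The same rotation therefore carries the simulated observation to one whose spike is $z$, although $w$ is never known.

In Regime (2) we attach a label to each row of $A$, carrying slightly more information about the corresponding entry of $u$ or $v$ than AMP obtains. The labels simulate $O(\log N)$ adaptively chosen rows and columns of $\tilde S$. What remains is a subcritical problem with unequal variances, to which the first construction applies.

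Our main contributions are as follows.

(i). We reduce the planted vector problem, in polynomial time, to (1.1) at every $d<c^{-1/4}$. The reduction preserves the singular vectors exactly and does not depend on their law.

(ii). We show that any estimator that improves on the state evolution risk by a constant solves a labelled non-Gaussian component analysis problem from linearly many samples, with quasi-polynomial overhead.

Several ingredients have precedents. A planted subspace was used as the top eigenspace of a Gaussian matrix in [BKW], to prove hardness of certification. Our backward construction is an approximate form of Blackwell's comparison of experiments [Bl]. Section 5.3 combines the conditioning technique of [Bo, CMW] with stochastic localization [El]. Lemma 4.3 is related to the local convexity argument of [Ce].

Section 2 states the main results, and Section 3 their statistical consequences. Section 4 collects the tools, and Section 5 contains the proofs.

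**Conventions.** We put $n=M+N$ and write $z=(z^1,z^2)\in\mathbb R^M\times\mathbb R^N$. The transpose is $A^*$. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. A standard Gaussian vector or matrix has independent $\mathcal N(0,1)$ entries, and $Z$ always denotes such an $M\times N$ matrix. The notation $O_{\mathbb P}(1)$ means tight.

Algorithms are randomized and use real arithmetic. They can draw Gaussian variables, compute singular value decompositions in polynomial time, and evaluate the posterior mean and variance of a scalar Gaussian channel. They are given $M$, $N$ and finitely many constants.

## 2. Main results

**Definition 2.1.** Let $z\in\mathbb R^n$, let $w\in\mathbb R^p$ be a unit vector, let $\sigma\in(0,1)$, and put $\omega=\sqrt{1-\sigma^2}$. We write $A\sim\mathsf H(z,w,\sigma)$ if

$$A=(\omega z+\sigma\xi)w^*+G(I-ww^*),\tag{2.1}$$

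where $\xi\in\mathbb R^n$ and $G\in\mathbb R^{n\times p}$ are independent and standard Gaussian.

The *planted vector problem* is to find, from $A$, a unit vector correlated with $w$. When $z$ has i.i.d. entries, this is non-Gaussian component analysis with $n$ samples in dimension $p$.

**Definition 2.2.** Let $D=\operatorname{diag}(D_1,D_2)$ be diagonal, with $D_1$ of size $M$ and $D_2$ of size $N$. Suppose that it is constant on the blocks $I_j$ of a partition that refines $\{1,\dots,M\}\cup\{M+1,\dots,n\}$. We call $D$, with this partition, *$\tau$-admissible* if

$$n_j:=|I_j|\ge\tau n,\qquad \tau\le D_{ii}\le\tau^{-1},\qquad \max\{\operatorname{Tr}D_1^4,\operatorname{Tr}D_2^4\}\le(1-\tau)n .$$

The subscript $[j]$ denotes restriction to the rows in $I_j$, and $[jj]$ the corresponding diagonal block. Define

$$Y_z=n^{-1/2}(D_1z^1)(D_2z^2)^*+Z.\tag{2.2}$$

**Theorem 2.3.** *For every $\tau\in(0,1)$ there are $\sigma_0,\delta>0$ and a randomized polynomial time map $\Phi$, which uses only $A$, $\sigma$, $D$ and the partition, with the following property. Fix $\sigma\in(0,\sigma_0]$ and $K,\epsilon>0$. There is $\epsilon'>0$ such that, for all large $n$,*

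$$\mathbb P(Y_z\in E)\ge\epsilon\quad\Longrightarrow\quad\mathbb P(\Phi(A)\in E)\ge\epsilon',\qquad A\sim\mathsf H(z,w,\sigma).$$

*This holds for every Borel set $E$, every $\tau$-admissible $D$, every $p\le\delta n$, every unit vector $w$, and every $z$ with $\max_j\big||z_{[j]}|-\sqrt{n_j}\big|\le K$.*

For Regime (1) we obtain the following result.

**Theorem 2.4.** *Let $d<c^{-1/4}$ and $\epsilon>0$. There are $\sigma_0,\delta,\epsilon_0>0$ such that the following holds. Let $(u,v)$ have any law for which $|u|-\sqrt M$ and $|v|-\sqrt N$ are $O_{\mathbb P}(1)$. Suppose that an estimator $\hat S=\hat S(\tilde S)$ satisfies*

$$\limsup_{N\to\infty}\mathbb P\big(|\langle\hat S,S\rangle|>\epsilon\|\hat S\|_F\|S\|_F\big)>0.$$

*Then, for each fixed $\sigma\in(0,\sigma_0]$ and any $p\le\delta N$, one call to $\hat S$ and polynomial additional time suffice to compute from $A\sim\mathsf H((u,v),w,\sigma)$ a unit vector $\hat w$ with*

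$$\limsup_{N\to\infty}\mathbb P(|\langle\hat w,w\rangle|\ge\epsilon_0)>0.$$

In Regime (2), let $\pi_1,\pi_2$ be compactly supported laws with second moment one and positive variance. Let $u\sim\pi_1^{\otimes M}$ and $v\sim\pi_2^{\otimes N}$ be independent. For independent $x\sim\pi_i$ and $g\sim\mathcal N(0,1)$, put

$$q_i(\gamma)=\mathbb E\big(\mathbb E[x\mid\gamma x+\sqrt\gamma\, g]\big)^2,\qquad F(\gamma)=cd^2q_2\big(d^2q_1(\gamma)\big).$$

The *state evolution risk* is

$$R_*=d^2\big[1-q_1(\gamma_*)\,q_2(d^2q_1(\gamma_*))\big],\qquad \gamma_*=\inf\{\gamma>0:F(\gamma)<\gamma\}.\tag{2.3}$$

**Definition 2.5.** A law $\mathsf L$ of a pair $(\ell,z)\in\mathbb R^2\times\mathbb R$ is *standardized* if all moments of $z$ are finite, $\mathbb E[z\mid\ell]=0$ and $\mathbb E[z^2\mid\ell]=1$. A *labelled sample* is obtained by drawing $(\ell,z)\sim\mathsf L$ and revealing $\ell$ together with one row $a\sim\mathsf H(z,w,\sigma)$. Different samples are independent and share the same $w$.

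**Theorem 2.6.** *Suppose that an estimator with running time $\mathcal T(N)$ satisfies*

$$\liminf_{N\to\infty}\mathbb E\|\hat S-S\|_F^2<R_*.$$

*Then there are a standardized law $\mathsf L$ and constants $\sigma,\delta,\epsilon_0,C>0$, all independent of $N$, and an algorithm with running time $N^{O(\log N)}\mathcal T(N)$, such that the following holds for infinitely many $N$. For $p=\lfloor\delta N\rfloor$ and every unit vector $w\in\mathbb R^p$, the algorithm uses at most $Cp$ labelled samples and, with probability at least $1/2$, returns a unit vector with $|\langle\hat w,w\rangle|\ge\epsilon_0$.*

The conclusion contradicts the following hypothesis when $\mathcal T$ is quasi-polynomial.

**Conjecture 2.7.** Fix a standardized law and constants $\sigma\in(0,1)$ and $C,\epsilon>0$, and let $w$ be uniform on the sphere. Every algorithm that uses $Cp$ labelled samples and time $\exp((\log p)^{O(1)})$ satisfies $\mathbb P(|\langle\hat w,w\rangle|\ge\epsilon)\to0$.

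**Remark 2.8.** With a constant label, this problem is non-Gaussian component analysis. When $z$ is marginally Gaussian, it is a single index model of generative exponent at least three. Statistical query, low degree and sum of squares bounds for these problems indicate that about $p^{3/2}$ samples or more are needed [DKS, DPLB, MaW, DKPP]. Conjecture 2.7 puts the two problems in a common form and asks only for a superlinear bound. The constant noise level $\sigma$ excludes the lattice methods of [ZSWB].

**Remark 2.9.** Theorems 2.3, 2.4 and 2.6 are unconditional. The lower bounds in Section 3 depend on the stated hardness hypotheses, which we do not derive from planted clique or from a worst case assumption. We treat only Gaussian noise, and in Regime (2) only rank one.

## 3. Statistical applications

### 3.1. Sparse estimation

Fix $a\in(1/2,1)$ and put $k=\lfloor N^a\rfloor$. Let $u_1,\dots,u_r$ and $v_1,\dots,v_r$ be independent and uniform among the vectors with exactly $k$ nonzero entries, equal to $\pm\sqrt{M/k}$ and $\pm\sqrt{N/k}$ respectively. For fixed $d_1>\dots>d_r>0$, none equal to $c^{-1/4}$, put

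$$S=\sum_{i=1}^rS_i,\qquad S_i=\frac{d_i}{\sqrt{MN}}u_iv_i^*,\qquad L_*=\sum_{i:\,d_i<c^{-1/4}}d_i^2 .$$

**Assumption 3.1.** There is a sequence $p=o(N)$ such that, for every fixed $\sigma\in(0,1)$ and uniform $w$, every polynomial time algorithm given $A\sim\mathsf H((u_1,v_1),w,\sigma)$ has $\langle\hat w,w\rangle\to0$ in probability.

This is a noisy planted sparse vector problem. Its conjectured hard range is $kp\gg N^{3/2}$, up to logarithms [MaW]. This range contains $p=N^b$ for every $b\in(3/2-a,1)$.

**Corollary 3.2.** *Under Assumption 3.1, every polynomial time estimator satisfies $\|\hat S-S\|_F^2\ge L_*-o_{\mathbb P}(1)$. Unconditionally, a polynomial time estimator has loss $L_*+o_{\mathbb P}(1)$, and exhaustive search has loss $o_{\mathbb P}(1)$.*

The quantity $L_*$ is the loss left by the stepwise SVD in [Di, Theorem 3.4], which concerns bounded sparsity. Under Assumption 3.1, it is the exact price of computational efficiency at sparsity $N^a$.

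*Proof.* An estimator for this model gives a randomized estimator for the model $S_i+X$, by simulating the other components. Hence Theorem 2.4 gives $\langle\hat S,S_i\rangle=o_{\mathbb P}(1)\|\hat S\|_F$ whenever $d_i<c^{-1/4}$. Let $S'$ be the sum of these components. The $S_i$ are asymptotically orthogonal, so $\|S'\|_F^2\to L_*$ in probability and

$$\|S-\hat S\|_F\|S'\|_F\ge\langle S-\hat S,S'\rangle=L_*-o_{\mathbb P}(1)\big(1+\|S-\hat S\|_F\big).$$

This proves the lower bound.

The upper bounds are routine. By a union bound, the largest operator norm of an $O(k)\times O(k)$ submatrix of $X$ is $o_{\mathbb P}(1)$. Least squares over matrices of rank at most $r$ supported on an $rk\times rk$ submatrix is therefore consistent.

Now let $d_i>c^{-1/4}$, and let $\tilde u_i$ be the $i$-th left singular vector of $\tilde S$. By [Di, Theorem 2.3], its projection on the span of $u_1,\dots,u_r$ is a multiple of $u_i/\sqrt M$ up to $o_{\mathbb P}(1)$, with coefficient bounded away from zero. Its remaining part is rotation invariant in the orthogonal complement, so the $2k$ largest entries of that part have norm $o_{\mathbb P}(1)$.

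Keeping the $k$ largest entries of $\tilde u_i$ in absolute value and normalizing thus gives $\hat u_i=\pm u_i/\sqrt M+o_{\mathbb P}(1)$. Define $\hat v_i$ likewise. The sum of $(\hat u_i^*\tilde S\hat v_i)\hat u_i\hat v_i^*$ over these $i$ equals $S-S'+o_{\mathbb P}(1)$. ∎

### 3.2. Estimation under a product prior

Theorem 2.6 immediately gives the following.

**Corollary 3.3.** *Under Conjecture 2.7, for all $c,d>0$ and all priors as in Regime (2), every quasi-polynomial time estimator satisfies*

$$\liminf_{N\to\infty}\mathbb E\|\hat S-S\|_F^2\ge R_*.$$

This bound is attained. The limiting risk of Bayes AMP, with spectral initialization when the priors are centered, tends to $R_*$ as the number of iterations grows [MV]. The possible exceptions are the values of $d$ at which $F$ is tangent to the diagonal at a fixed point.

With $q_i(\gamma)=\gamma/(1+\gamma)$, formula (2.3) gives the risk of the optimal rotation invariant estimator [GD]. The difference between the two values measures what the prior is worth to an efficient algorithm. For centered priors, $F(0)=0$ and $F'(0)=cd^4$. Thus $R_*=d^2$ for $d<c^{-1/4}$, and the difference vanishes.

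## 4. Basic tools

For sequences of laws, we write $P\triangleleft Q$ (contiguity) if $Q(E_n)\to0$ implies $P(E_n)\to0$. This relation is transitive and passes to subsequences. It is preserved by applying the same Markov kernel to both laws, and by changing either law by $o(1)$ in total variation. It holds whenever, on an event of $P$-probability $1-o(1)$, the density $dP/dQ$ exists and is tight under $P$.

**Lemma 4.1.** *Let $h,h'$ be vector valued functions of a random element $\Xi$, with $|h-h'|=O_{\mathbb P}(1)$. Let $\xi$ be standard Gaussian and independent of $\Xi$. For fixed $\sigma>0$, the laws of $(\Xi,h+\sigma\xi)$ and $(\Xi,h'+\sigma\xi)$ are mutually contiguous.*

*Proof.* Under the first law, the log likelihood ratio equals $\langle h-h',\xi\rangle/\sigma+|h-h'|^2/(2\sigma^2)$, which is tight. The other direction is symmetric. ∎

**Lemma 4.2.** *Let $\varphi$ be continuous on a compact set of pairs $(a,b)\in\mathbb R^M\times\mathbb R^N$, and let $g,h$ be independent standard Gaussian vectors. Then*

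$$\mathbb E\max\{\langle a,Zb\rangle+\varphi(a,b)\}\le\mathbb E\max\{|b|\langle a,g\rangle+|a|\langle b,h\rangle+\varphi(a,b)\}.$$

*Proof.* Add $|a||b|g_0$ to the first process, with an independent $g_0\sim\mathcal N(0,1)$. This does not decrease its expected maximum. The two processes then have the same means and variances, and the first covariance exceeds the second by

$$(|a||a'|-\langle a,a'\rangle)(|b||b'|-\langle b,b'\rangle)\ge0.$$

The Sudakov–Fernique inequality [AT, Theorem 2.2.3] applies. ∎

In particular, a matrix with $p$ independent $\mathcal N(0,B)$ columns has expected norm at most $\sqrt{\operatorname{Tr}B}+\sqrt{p\|B\|}$. We also use that the smallest singular value of a standard Gaussian $m\times p$ matrix is at least $\sqrt m-\sqrt p-t$ with probability at least $1-e^{-t^2/2}$ [DS].

In the next two lemmas, $D$ is $\tau$-admissible and $P$ is the law of $(z,Y)$, where $z$ is standard Gaussian and $Y=Y_z$. Put $m_i=\operatorname{Tr}D_i^2/n$ and

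$$J(Y)=\begin{pmatrix}I+m_2D_1^2&-n^{-1/2}D_1YD_2\\-n^{-1/2}D_2Y^*D_1&I+m_1D_2^2\end{pmatrix}.\tag{4.1}$$

The following lemma is where the threshold enters.

**Lemma 4.3.** *There is $\mu=\mu(\tau)\in(0,1)$ such that $\mu I\preceq J\preceq\mu^{-1}I$ with $P$-probability $1-o(1)$.*

*Proof.* Put $\kappa=1-\tau/2$ and $b_i=D_i^2z^i/\sqrt n$. With probability $1-o(1)$ we have $|b_i|^2\le\kappa$. We condition on such a $z$. The upper bound follows from $\|Z\|\le3\sqrt n$, which has probability $1-o(1)$.

For a unit vector $x=(x_1,x_2)$, put $a_i=|D_ix_i|$. Then

$$x^*Jx=1+m_2a_1^2+m_1a_2^2-2\langle x_1,b_1\rangle\langle x_2,b_2\rangle-2n^{-1/2}\langle D_1x_1,ZD_2x_2\rangle .$$

By Lemma 4.2, $\mathbb E\lambda_{\min}(J)\ge\mathbb E\min_xH(x)$, where $H$ is obtained by replacing the last term with

$$-2a_2\langle x_1,g_1\rangle-2a_1\langle x_2,g_2\rangle,\qquad g_i\sim\mathcal N(0,D_i^2/n)\ \text{ independent}.$$

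Below, $o(1)$ denotes errors whose supremum over $x$ tends to zero in every $L^q$, $q<\infty$. We have

$$|g_i|^2=m_i+o(1),\qquad\langle g_i,b_i\rangle=o(1),\qquad|D_ig_i|\le\sqrt\kappa+o(1).$$

Put $y_1=x_1-a_2g_1$ and $y_2=x_2-a_1g_2$. Completing the squares gives

$$H(x)=|y|^2-2\langle y_1,b_1\rangle\langle y_2,b_2\rangle+o(1)\ge(1-\kappa)|y|^2-o(1).$$

Moreover, $a_1\le|y_1|/\tau+\sqrt\kappa\,a_2+o(1)$, and the same holds with the indices exchanged. Hence $a_1+a_2\le C_\tau|y|+o(1)$, and

$$1=|x|\le|y|+a_2|g_1|+a_1|g_2|\le C'_\tau|y|+o(1).$$

Thus, for large $n$, $\mathbb E\lambda_{\min}(J)$ is at least a positive constant depending only on $\tau$. Since $\lambda_{\min}(J)$ is an $O(n^{-1/2})$-Lipschitz function of $Z$, Gaussian concentration completes the proof. ∎

Let $\Sigma(Y)=J(Y)^{-1}$ on the event of Lemma 4.3, and $\Sigma(Y)=I$ otherwise. Let $P'$ be the law under which $Y$ has the same marginal as under $P$, and $z\sim\mathcal N(0,\Sigma(Y))$ given $Y$.

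**Lemma 4.4.** *We have $\operatorname{Tr}\Sigma_{[jj]}=n_j+O_{\mathbb P}(\sqrt n)$ for every $j$, and $P\triangleleft P'$.*

*Proof.* Put $\Delta_i=|D_iz^i|^2-nm_i$ and $\Psi(z)=\Delta_1\Delta_2/(2n)$. By Bayes' formula, the density of $z$ given $Y$ under $P$ is proportional to

$$\exp\Big(-\frac{|z|^2}2+\frac{\langle D_1z^1,YD_2z^2\rangle}{\sqrt n}-\frac{|D_1z^1|^2|D_2z^2|^2}{2n}\Big)\ \propto\ e^{-z^*Jz/2-\Psi(z)} .$$

Integration by parts gives $\mathbb E[\langle Bz,Jz+\nabla\Psi\rangle\mid Y]=\operatorname{Tr}B$ for any matrix $B=B(Y)$. Work on the event of Lemma 4.3, and take $B=\Sigma E_j$, where $E_j$ is the coordinate projection on $I_j$. We obtain

$$\operatorname{Tr}\Sigma_{[jj]}-n_j=\mathbb E\big[\,|z_{[j]}|^2-n_j+\langle\Sigma E_jz,\nabla\Psi\rangle\,\big|\,Y\big].$$

Here $|\nabla\Psi|\le C(|\Delta_1|+|\Delta_2|)|z|/n$, and $z$ is marginally standard Gaussian. The right side is therefore $O(\sqrt n)$ in $L^1$ on this event. This proves the first claim.

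Since $D$ is constant on blocks, the conditional mean of $\Delta_i$ under $P'$ is $O_{\mathbb P}(\sqrt n)$. Its conditional variance is $O(n)$. Hence $\mathbb E'[\,|\Psi|\mid Y]=O_{\mathbb P}(1)$. On the same event, Jensen's inequality gives

$$\frac{dP}{dP'}=\frac{e^{-\Psi}}{\mathbb E'[e^{-\Psi}\mid Y]}\le\exp\big(|\Psi|+\mathbb E'[\,|\Psi|\mid Y]\big).$$

The right side is tight under $P$. ∎

The next lemma turns information about $z$ into information about $w$. Its hypotheses on $\xi$ and $G$ hold with probability $1-o(1)$ when $p\le n$.

**Lemma 4.5.** *In (2.1), suppose that $|z|,|\xi|\le2\sqrt n$ and $\|G\|\le3\sqrt n$. Let $U$ be a matrix with $|U^*z|\ge\epsilon\sqrt n\|U\|_F>0$, and let $\sigma\le\epsilon/32$. For an independent standard Gaussian vector $g$, with probability at least $1/3$, the normalization $\hat w$ of $A^*Ug$ satisfies $|\langle\hat w,w\rangle|\ge\epsilon/112$.*

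*Proof.* We have $|\langle z,Ug\rangle|\ge|U^*z|/2$ with probability at least $0.6$, and $|Ug|\le2\|U\|_F$ with probability at least $3/4$. On both events, $b=Ug/|Ug|$ satisfies $|\langle b,z\rangle|\ge\epsilon\sqrt n/4$.

The hypotheses force $\epsilon\le2$, so $\omega\ge1/2$. Therefore $|\langle b,Aw\rangle|\ge\epsilon\sqrt n/8-2\sigma\sqrt n\ge\epsilon\sqrt n/16$. Finally, $|A^*b|\le\|A\|\le7\sqrt n$. ∎

**Lemma 4.6.** *Let $(\mathcal F_k)$ be a filtration, and let $\Pi_0,\dots,\Pi_T$ be orthogonal projections summing to the identity, with $\Pi_k$ measurable for $\mathcal F_k$. Suppose that $\zeta_k$ is $\mathcal F_{k+1}$-measurable and has law $\mathcal N(0,\Pi_k)$ given $\mathcal F_k$. Then $\sum_k\zeta_k$ is standard Gaussian and independent of $\mathcal F_0$.*

*Proof.* For fixed $t$, the process $\exp\sum_{k<l}(\mathrm i\langle t,\zeta_k\rangle+|\Pi_kt|^2/2)$ is a bounded martingale in $l$, and $\sum_k|\Pi_kt|^2=|t|^2$. ∎

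Finally, we recall the scalar Gaussian channel [El, GWSV]. Let $x\sim\pi_i$ and $y(t)=tx+\mathrm B(t)$, where $\mathrm B$ is a Brownian motion. The conditional mean $\hat x(t)$ and variance $V(t)$ of $x$, given the path up to time $t$, depend only on $t$ and $y(t)$. Given $y(t)$, the earlier path is a Brownian bridge independent of $x$.

We have $d\hat x=V\,d\tilde{\mathrm B}$ for a Brownian motion $\tilde{\mathrm B}$, and $V$ is positive and bounded. The function $q_i$ is smooth on $[0,\infty)$, and for $s<t$,

$$q_i'(t)=\mathbb EV(t)^2>0,\qquad\mathbb E(\hat x(t)-\hat x(s))^2=q_i(t)-q_i(s),\qquad\mathbb E(\hat x(t)-\hat x(s))^4\le C(t-s)^2.\tag{4.2}$$

## 5. Proofs of Theorems 2.3, 2.4 and 2.6

### 5.1. The reduction

With $\mu$ from Lemma 4.3, put $s^2=\sigma_0^2=\mu/4$. Put $\lambda_j=1-p/n_j$, and let $\Lambda$ be the diagonal matrix equal to $\lambda_j$ on $I_j$. We take $\delta\le\tau/2$, so that $\lambda_j\ge1/2$.

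Let $\mathbb O=\prod_jO(n_j)$. An element $O=\operatorname{diag}(O^1,O^2)$ of this group acts by $z\mapsto Oz$ and $Y\mapsto O\cdot Y=O^1Y(O^2)^*$.

**Algorithm 1 (the map $\Phi$).** The input is $A$. Put $\Gamma_j=A_{[j]}^*A_{[j]}$.

1. Draw $Y'$ from the marginal of $P$. Define the positive definite matrix $B$ by
$$\omega^2\Lambda B\Lambda=\Sigma(Y')-(\sigma^2+s^2)I.\tag{5.1}$$
2. Draw $W\in\mathbb R^{n\times p}$ with independent $\mathcal N(0,B)$ columns.
3. For each $j$, draw a uniform $n_j\times p$ matrix $F_j$ with orthonormal columns. Put $\Pi_j=F_jF_j^*$ and $R_j=\Gamma_j-W_{[j]}^*(I-\Pi_j)W_{[j]}$. If some $R_j$ is not positive definite, stop and return $0$. Otherwise put
$$A'_{[j]}=(I-\Pi_j)W_{[j]}+F_jR_j^{1/2}.$$
4. Draw $O\in\mathbb O$ uniformly subject to $OA'=A$, and return $O\cdot Y'$.

The Gram matrix of $A'_{[j]}$ is $\Gamma_j$, so Step 4 is possible. It is carried out by completing $A_{[j]}\Gamma_j^{-1/2}$ and $A'_{[j]}\Gamma_j^{-1/2}$ to orthonormal bases at random. All steps take polynomial time.

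*Proof of Theorem 2.3.* Let $P_z$ and $Q_z$ be the laws of $Y_z$ and $\Phi(A)$. By passing to a sequence of counterexamples, it suffices to prove $P_z\triangleleft Q_z$ along an arbitrary sequence of permitted $(D,p,w,z)$.

We first take $z$ to be standard Gaussian. Let $Q$ be the resulting law of $(z,\Phi(A))$. We will show that $P\triangleleft Q$. Under $Q$, the matrix $A$ is standard Gaussian, and

$$z=\omega Aw+\sigma\xi',\tag{5.2}$$

where $\xi'=\sigma z-\omega\xi$ is standard Gaussian and independent of $A$.

*Step 1: the algorithm rarely stops.* By (5.1) and Lemma 4.4,

$$\lambda_j^2\operatorname{Tr}B_{[jj]}=(1-s^2/\omega^2)\,n_j+O_{\mathbb P}(\sqrt n),\qquad\|B\|\le8/\mu.\tag{5.3}$$

The bounds following Lemma 4.2 and Gaussian concentration give

$$\|W_{[j]}\|\le\frac{\sqrt{(1-s^2)n_j}}{1-\delta/\tau}+\sqrt{8\delta n/\mu}+o_{\mathbb P}(\sqrt n),\qquad\lambda_{\min}(\Gamma_j)^{1/2}\ge\sqrt{n_j}-\sqrt{\delta n}-o_{\mathbb P}(\sqrt n).$$

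For sufficiently small $\delta=\delta(\tau)$, all $R_j$ are therefore positive definite with probability $1-o(1)$.

*Step 2: the law of $A'w$.* Put $x=Ww$. Given $Y'$, it has law $\mathcal N(0,B)$. Multiplying $F_j$ on the right by an independent Haar orthogonal matrix preserves its law, and changes neither $\Pi_j$ nor $R_j$. Hence, up to $o(1)$ in total variation, $(Y',A'w)$ has the law of $(Y',\zeta)$, where

$$\zeta_{[j]}=(I-\Pi_j)x_{[j]}+\big(w^*\Gamma_jw-|(I-\Pi_j)x_{[j]}|^2\big)_+^{1/2}e_j$$

and $e_j$ is a uniform unit vector in the range of $\Pi_j$. The variables $w^*\Gamma_jw\sim\chi^2_{n_j}$ and the pairs $(\Pi_j,e_j)$ are independent of each other and of $(Y',x)$.

We compare $\zeta$ with $\zeta^\circ=\Lambda x+(s/\omega)g$, where $g$ is an independent standard Gaussian vector. Given $(Y',x)$, each of these two vectors has independent blocks, and the law of block $j$ is invariant under the orthogonal maps that fix $x_{[j]}$. We can therefore couple them so that

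$$\zeta_{[j]}=a_j\frac{x_{[j]}}{|x_{[j]}|}+b_j\nu_j,\qquad\zeta^\circ_{[j]}=a_j^\circ\frac{x_{[j]}}{|x_{[j]}|}+b_j^\circ\nu_j,$$

with $b_j,b_j^\circ\ge0$ and a common unit vector $\nu_j\perp x_{[j]}$. Clearly

$$a_j^\circ=\lambda_j|x_{[j]}|+O_{\mathbb P}(1),\qquad b_j^\circ=(s/\omega)\sqrt{n_j}+O_{\mathbb P}(1).\tag{5.4}$$

We claim that $a_j,b_j$ satisfy the same estimates. By (5.3), $\lambda_j^2|x_{[j]}|^2=(1-s^2/\omega^2)n_j+O_{\mathbb P}(\sqrt n)$. For a fixed unit vector $e$,

$$|(I-\Pi_j)e|^2=\lambda_j+O_{\mathbb P}(n^{-1/2}),\qquad\langle e_j,e\rangle=O_{\mathbb P}(n^{-1/2}).$$

This gives $a_j=\lambda_j|x_{[j]}|+O_{\mathbb P}(1)$. With probability $1-o(1)$ we also have $a_j^2+b_j^2=w^*\Gamma_jw=n_j+O_{\mathbb P}(\sqrt n)$. Hence $b_j^2=s^2n_j/\omega^2+O_{\mathbb P}(\sqrt n)$, and the claim follows.

We conclude that $|\zeta-\zeta^\circ|=O_{\mathbb P}(1)$. Let $\xi''$ be an independent standard Gaussian vector. By (5.1), the pair $(\omega\zeta^\circ+\sigma\xi'',Y')$ has law $P'$. Lemmas 4.4 and 4.1 now give

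$$P\ \triangleleft\ P'\ \triangleleft\ \operatorname{Law}(\omega A'w+\sigma\xi'',\,Y').\tag{5.5}$$

*Step 3: the rotation.* The first three steps of the algorithm use $A$ only through $(\Gamma_j)$. Given these Gram matrices and the outcome of those steps, $A$ is uniform on the $\mathbb O$-orbit of $A'$. Thus $O$ is conditionally Haar distributed. By (5.2),

$$(z,\Phi(A))=\big(O(\omega A'w+\sigma O^*\xi'),\ O\cdot Y'\big),$$

and $O^*\xi'$ is standard Gaussian and independent of $(O,A',Y')$. So, up to $o(1)$ in total variation, $Q$ is obtained from the last law in (5.5) by an independent Haar rotation. This rotation leaves $P$ invariant, because $D$ is constant on blocks. Hence $P\triangleleft Q$.

*Step 4: deterministic vectors.* Let $z$ now be as in the theorem, and suppose that $Q_z(E)\to0$. For a standard Gaussian vector $z'$, define $z''$ by

$$z''_{[j]}=|z'_{[j]}|\,z_{[j]}/|z_{[j]}|.$$

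Then $|z''-z|=O_{\mathbb P}(1)$. Lemma 4.1, applied to the noise $\xi$ in (2.1), gives $\mathbb E\,Q_{z''}(E)\to0$.

Consider the following randomized test on pairs $(z',Y)$. Choose $O\in\mathbb O$ uniformly subject to $Oz'=z''$, and accept if $O\cdot Y\in E$. The kernels $z\mapsto P_z$ and $z\mapsto Q_z$ are $\mathbb O$-equivariant. The acceptance probability is therefore $\mathbb E\,Q_{z''}(E)$ under $Q$, and $\mathbb E\,P_{z''}(E)$ under $P$. Since $P\triangleleft Q$, the latter also tends to zero.

Finally, the signals in $Y_z$ and $Y_{z''}$ differ by $O_{\mathbb P}(1)$ in Frobenius norm. Lemma 4.1 gives $P_z(E)\to0$. ∎

**Remark 5.1.** Suppose that $(D,z)$ and the partition are functions of a random element $\Xi$, independent of the Gaussian variables in (2.1) and (2.2). Suppose also that $D$ is $\tau$-admissible with probability $1-o(1)$, and that $|z_{[j]}|-\sqrt{n_j}=O_{\mathbb P}(1)$. Then

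$$\operatorname{Law}(\Xi,Y_z)\triangleleft\operatorname{Law}(\Xi,\Phi(A)).$$

Indeed, consider an event of probability at least $4\epsilon$ under the first law. For a suitable fixed $K$ and large $n$, with probability at least $\epsilon$ the hypotheses of Theorem 2.3 hold and the event has conditional probability at least $\epsilon$ given $\Xi$. Its probability under the second law is then at least $\epsilon\epsilon'$.

### 5.2. The spectral threshold

Put $\theta=d/\sqrt M$, so that $\sqrt N\tilde S=\theta uv^*+Z$.

*Proof of Theorem 2.4.* Use the partition with two blocks. Take $D_1=a_1I$ and $D_2=a_2I$, where $a_1a_2=\theta\sqrt n$ and $Ma_1^4=Na_2^4$. Then

$$(\operatorname{Tr}D_i^4/n)^2=d^4N/M\to cd^4<1.$$

So $D$ is $\tau$-admissible for some $\tau=\tau(c,d)$, and $Y_z=\sqrt N\tilde S$ for $z=(u,v)$.

Apply the estimator to $\Phi(A)/\sqrt N$. By Remark 5.1, along a subsequence, its output satisfies $|\langle\hat S,S\rangle|>\epsilon\|\hat S\|_F\|S\|_F$ with probability bounded away from zero. On this event $|\hat S^*u|>\epsilon|u|\|\hat S\|_F$. Decrease $\sigma_0$ if necessary, and apply Lemma 4.5 with $U$ equal to $\hat S$ followed by $N$ zero rows. ∎

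### 5.3. The exact risk

*Proof of Theorem 2.6.* Choose $\epsilon>0$ and a subsequence along which $\mathbb E\|\hat S-S\|_F^2\le R_*-2\epsilon$. We work along this subsequence.

*Step 1: a schedule with slack.* For $\eta>0$, put

$$\varphi_1=(1+\eta)d^2q_1,\qquad\varphi_2=(1+\eta)cd^2q_2,\qquad H(\gamma)=\gamma-\varphi_2(\eta+\varphi_1(\gamma)).$$

By (2.3), we can choose $\bar\gamma$ close to $\gamma_*$ with $F(\bar\gamma)<\bar\gamma$, and then $\eta$ small, so that

$$H(\bar\gamma)>0,\qquad d^2\big[1-q_1(\bar\gamma)\,q_2(\eta+\varphi_1(\bar\gamma))\big]\ge R_*-\epsilon.$$

Note that $H(0)<0$. By Sard's theorem, $H$ has a regular value $h\in(0,H(\bar\gamma))$. Let $\alpha$ be the smallest solution of $H(\alpha)=h$, and put $\beta=\eta+\varphi_1(\alpha)$. Then $\alpha<\bar\gamma$ and $H'(\alpha)>0$. Consequently

$$d^2[1-q_1(\alpha)q_2(\beta)]\ge R_*-\epsilon,\qquad\rho^2:=\varphi_1'(\alpha)\varphi_2'(\beta)\in(0,1).\tag{5.6}$$

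Define $\alpha_0=\beta_0=0$ and

$$\alpha_{k+1}=h+\varphi_2(\beta_k),\qquad\beta_{k+1}=\eta+\varphi_1(\alpha_k).\tag{5.7}$$

These sequences increase strictly to the least fixed point, which is $(\alpha,\beta)$. Put $\Delta_k=\alpha_{k+1}-\alpha_k$ and $\Delta'_k=\beta_{k+1}-\beta_k$.

By the mean value theorem, $\Delta_{k+2}/\Delta_k$ and $\Delta'_{k+2}/\Delta'_k$ tend to $\rho^2$. Thus $(\alpha_k,\beta_k)$ converges geometrically. By smoothness, the deviations of these ratios from $\rho^2$ are then summable, and so

$$C^{-1}\rho^k\le\Delta_k,\ \Delta'_k\le C\rho^k.\tag{5.8}$$

*Step 2: the labelled law.* Choose a side $i\in\{1,2\}$ uniformly, and draw $x\sim\pi_i$. Run the scalar channel up to time $t=\alpha$ if $i=1$, and $t=\beta$ if $i=2$. Let $\mathsf L$ be the law of

$$\ell=(i,y(t)),\qquad z=\frac{x-\hat x(t)}{\sqrt{V(t)}}.$$

The posterior has density at least $e^{-C(1+|y(t)|)}$ with respect to $\pi_i$. Hence $V(t)\ge e^{-C(1+|y(t)|)}\operatorname{Var}(\pi_i)$, and all moments of $z$ are finite. Thus $\mathsf L$ is standardized.

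Among $3n$ labelled samples there are, with probability $1-o(1)$, at least $M$ of side $1$ and $N$ of side $2$. Keep the first $M$ and $N$ of them. Their hidden values of $x$ form vectors $u\sim\pi_1^{\otimes M}$ and $v\sim\pi_2^{\otimes N}$, and their rows form $A\sim\mathsf H(z,w,\sigma)$.

By drawing Brownian bridges, the algorithm extends the labels to paths $y(t)\in\mathbb R^M$, $t\le\alpha$, and $y'(t)\in\mathbb R^N$, $t\le\beta$. Let $\hat u^k,\hat v^k$ be the vectors of conditional means at times $\alpha_k,\beta_k$, and put $\hat u^{-1}=0$, $\hat v^{-1}=0$. Let $\hat u,\hat v$ be the conditional means at times $\alpha,\beta$. Then

$$u-\hat u=\mathcal D_1z^1,\qquad v-\hat v=\mathcal D_2z^2,$$

where $\mathcal D_1,\mathcal D_2$ are the known diagonal matrices of conditional standard deviations.

*Step 3: the residual matrix.* By (4.2) and (5.6),

$$cd^4\,\mathbb E(\mathcal D_1)_{11}^4\,\mathbb E(\mathcal D_2)_{11}^4<1.$$

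Round the diagonal entries up to a positive grid, fine enough that this inequality persists. Call the results $\bar{\mathcal D}_1,\bar{\mathcal D}_2$, and partition the indices by side and rounded value. Put $D_i=a_i\bar{\mathcal D}_i$, where $a_1a_2=\theta\sqrt n$ and $\operatorname{Tr}D_1^4=\operatorname{Tr}D_2^4$.

By the law of large numbers, $D$ is $\tau$-admissible with probability $1-o(1)$, for a fixed $\tau>0$. Since $\mathsf L$ is standardized and the blocks depend only on the labels, $|z_{[j]}|^2=n_j+O_{\mathbb P}(\sqrt n)$. Take $\delta$ and $\sigma_0$ from Theorem 2.3, and let $\sigma\le\sigma_0$.

Now multiply entry $(i,j)$ of $\Phi(A)$ by

$$\chi_{ij}=\frac{(\mathcal D_1)_{ii}(\mathcal D_2)_{jj}}{(\bar{\mathcal D}_1)_{ii}(\bar{\mathcal D}_2)_{jj}}\le1,$$

and add independent $\mathcal N(0,1-\chi_{ij}^2)$ noise. Call the result $Y^{\rm red}$. The same operation applied to $Y_z$ produces a matrix with the conditional law of

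$$Y^{\rm res}=\theta(u-\hat u)(v-\hat v)^*+Z.$$

By Remark 5.1, the joint law of $u$, $v$, the paths and $Y^{\rm res}$ is contiguous to the joint law with $Y^{\rm red}$ in its place.

*Step 4: an exact representation of the observation.* Let $K$ be a large constant, and let $T$ be the largest integer with $N\rho^T\ge K$. Thus $T=O(\log N)$.

Apply the Gram–Schmidt procedure to $\hat u^0,\dots,\hat u^{T-1}$ to obtain orthonormal vectors $e_0,\dots,e_{T-1}$. If a vector lies in the span already constructed, choose the next $e_k$ by a fixed rule. Obtain $e'_k$ from the $\hat v^k$ in the same way. Define

$$P_k=I-\sum_{l<k}e_le_l^*,\qquad P_k'=I-\sum_{l<k}e_l'e_l'^*,\qquad t_k=\frac{\theta\langle v,e'_k\rangle}{\sqrt{\Delta_k}},\qquad t_k'=\frac{\theta\langle u,e_k\rangle}{\sqrt{\Delta_k'}}.$$

Fix $t_*\in((1+\eta)^{-1/2},1)$. When $|t_k|\le t_*$, put

$$r_k=t_k\,\frac{y(\alpha_{k+1})-y(\alpha_k)}{\sqrt{\Delta_k}}+\sqrt{1-t_k^2}\;g_k,\tag{5.9}$$

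where $g_k$ is a fresh standard Gaussian vector. Otherwise put $r_k=\theta\langle v,e_k'\rangle u+g_k$. Define $r_k'$ symmetrically, using $t_k'$, $y'$, $\Delta_k'$ and a fresh vector $g_k'$.

Let $\mathcal F_k$ be generated by $u$, $v$, the paths up to times $\alpha_k,\beta_k$, and $g_l,g_l'$ for $l<k$. Given $\mathcal F_k$, the vectors $r_k$ and $r'_k$ are independent Gaussian vectors with identity covariance. Their means are $\theta\langle v,e'_k\rangle u$ and $\theta\langle u,e_k\rangle v$.

Let $Y^0=\theta(u-\hat u^{T-1})(v-\hat v^{T-1})^*+Z$, with fresh noise $Z$, and define

$$Y=\sum_{k<T}\big(P_kr_ke_k'^*+e_kr_k'^*P'_{k+1}\big)+P_TY^0P_T'.\tag{5.10}$$

On $M\times N$ matrices, consider the maps

$$B\mapsto P_kBe_k'e_k'^*+e_ke_k^*BP_{k+1}'\quad(k<T),\qquad B\mapsto P_TBP_T'.$$

They are orthogonal projections. The $k$-th one equals $P_kBP_k'-P_{k+1}BP_{k+1}'$, so they sum to the identity. Also $P_T\hat u^{T-1}=0$ and $P_T'\hat v^{T-1}=0$.

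Lemma 4.6 now shows that $Y-\theta uv^*$ is standard Gaussian and independent of $(u,v)$. Thus $Y/\sqrt N$ is an exact observation from (1.1).

*Step 5: the coefficients are bounded.* Let $\Omega$ be the event that $|t_k|,|t_k'|\le t_*$ for all $k<T$. Since $e'_k\perp\hat v^{k-1}$,

$$|t_k|\le\frac{\theta|\hat v^k-\hat v^{k-1}|}{\sqrt{\Delta_k}}+\frac{\theta|\langle v-\hat v^k,e_k'\rangle|}{\sqrt{\Delta_k}}.$$

By (4.2), (5.7) and (5.8), the square of the first term has mean at most $(1+o(1))/(1+\eta)$ and variance at most $C/N$, uniformly in $k$.

Given $y'$ up to time $\beta_k$, the vector $e_k'$ is fixed, and $v-\hat v^k$ has independent, centered, bounded entries. The second term therefore has second moment at most $C/(N\rho^k)$. The same bounds hold for $t'_k$. Chebyshev's inequality gives

$$\mathbb P(\Omega^c)\le C\sum_{k<T}\Big(\frac1N+\frac1{N\rho^k}\Big)\le\frac{C'}K+o(1).\tag{5.11}$$

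*Step 6: running the estimator.* Put $\hat S_0=d\,\hat u\hat v^*/\sqrt{MN}$. This matrix is known to the algorithm, and

$$\mathbb E\|\hat S_0-S\|_F^2=d^2[1-q_1(\alpha)q_2(\beta)].$$

Let $\hat S=\hat S(Y/\sqrt N)$. By (5.6), the variable $\|\hat S_0-S\|_F^2-\|\hat S-S\|_F^2$ has mean at least $\epsilon$. It is bounded above by a constant, since the priors have compact support. Hence the event

$$\mathcal E=\big\{\|\hat S-S\|_F^2\le\|\hat S_0-S\|_F^2-\epsilon/2\big\}$$

has probability at least a positive constant that does not depend on $K$. By (5.11), we can fix $K$ so that $\mathbb P(\mathcal E\cap\Omega)$ is bounded away from zero.

We now modify (5.10) three times. Each modification keeps $\mathbb P(\mathcal E\cap\Omega)$ bounded away from zero.

(a) On $\Omega$, round each $t_k,t_k'$ towards zero to a multiple of $1/n$. Given $u$, $v$ and the complete paths, the vectors (5.9) are independent and Gaussian, with variance at least $1-t_*^2$. The expected relative entropy caused by rounding is $O(T/n)$, so the joint law changes by $o(1)$ in total variation.

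(b) Replace $Y^0$ by $Y^{\rm res}$. By (4.2) and (5.8),

$$\mathbb E|\hat u-\hat u^{T-1}|^2+\mathbb E|\hat v-\hat v^{T-1}|^2\le CN\rho^T=O(1).$$

The two signals therefore differ by $O_{\mathbb P}(1)$ in Frobenius norm, and Lemma 4.1 applies.

(c) Replace $Y^{\rm res}$ by $Y^{\rm red}$, using Step 3.

On $\Omega$, the only unknown quantities left in (5.10) are the $2T$ rounded coefficients. The algorithm tries all values in $n^{-1}\mathbb Z\cap[-t_*,t_*]$ for each of them, and runs the estimator on every resulting matrix. There are at most $(2n+1)^{2T}=N^{O(\log N)}$ runs. With probability bounded away from zero, one output $\hat S$ satisfies the inequality defining $\mathcal E$.

For this output, put $E=\hat S-\hat S_0$. Then $E\ne0$, and

$$2\langle E,S-\hat S_0\rangle\ge\epsilon/2+\|E\|_F^2\ge\sqrt{2\epsilon}\,\|E\|_F.$$

Since $uv^*-\hat u\hat v^*=(\mathcal D_1z^1)v^*+\hat u(\mathcal D_2z^2)^*$, the $n\times n$ block matrix $U=\operatorname{diag}(\mathcal D_1E,\mathcal D_2E^*)$ satisfies

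$$|U^*z|\ge\epsilon_1\sqrt n\,\|U\|_F>0.$$

Here $\epsilon_1>0$ depends only on $\epsilon$, $c$, $d$ and the priors. We may therefore take $\sigma=\min\{\sigma_0,\epsilon_1/32\}$ from the start.

Applying the construction of Lemma 4.5 to every run yields a list of $N^{O(\log N)}$ unit vectors. With probability bounded away from zero, one of them has correlation at least $\epsilon_1/112$ with $w$. All bounds are uniform in $w$. Repeating the procedure a constant number of times with fresh samples, and merging the lists, raises this probability to $3/4$.

*Step 7: selecting from the list.* Given $\ell$, the variable $z$ is bounded, so its moments are not all Gaussian. Hence there are a Hermite polynomial $\mathrm{He}_m$, $m\ge1$, and a rectangle $\mathcal B\subset\mathbb R^2$ such that

$$b:=\mathbb E[\mathbf 1(\ell\in\mathcal B)\,\mathrm{He}_m(z)]\ne0.$$

For a unit vector $\hat w$ and a fresh labelled sample $(\ell,a)$, the statistic $\mathbf 1(\ell\in\mathcal B)\,\mathrm{He}_m(\langle a,\hat w\rangle)$ has mean $b\,(\omega\langle\hat w,w\rangle)^m$ and bounded variance.

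Take $\lfloor\sqrt n\rfloor$ groups of $\lfloor\sqrt n\rfloor$ fresh samples, and compute the median of the group averages. It is within $Cn^{-1/4}$ of the mean, except with probability $e^{-\sqrt n/C}$. With probability $1-o(1)$ this holds for the whole list.

Return the vector whose median is largest in absolute value. Its correlation with $w$ is within $o(1)$ of the best in the list. The total number of samples is $O(n)=O(p)$, so the theorem holds with $\epsilon_0=\epsilon_1/224$. ∎
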